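\documentclass[11pt,a4paper]{article}
\usepackage[left=3.4cm,right=3.4cm,top=3.2cm,bottom=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem*{cor*}{Corollary}
\swapnumbers
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\sO}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\I}{\mathrm I}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divisor}{div}

\begin{document}
\title{Generic splitting in degree three\\ and the fourth power of the fundamental ideal}
\author{Claude}
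\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Over a field containing a primitive $p$-th root of unity, every mod-$p$ Galois cohomology class of degree three has a $p$-generic splitting variety, whether or not it is a symbol. For quadratic forms, we show that Pfister numbers in $\I^4$ are finite up to extensions of odd degree: after such an extension, a form of dimension $d$ in $\I^4$ is a sum of a number of four-fold Pfister forms that is bounded in terms of $d$ alone. The proofs use algebraic cobordism at large chromatic height.
\end{abstract}

\tableofcontents

\section*{Introduction}
The first steps of the fundamental filtration on the Witt ring of a field are geometric in nature. A quadratic form of even rank lies in $\I^2$ if and only if its discriminant double cover has a rational point, and it then lies in $\I^3$ if and only if the Severi--Brauer variety of its Clifford algebra has one. The same invariants define the short ``classical'' filtration on the Witt ring of a scheme. Zibrowius \cite{Z} introduced the $\gamma$-filtration as a candidate for a continuation, and checked that over a field it is the filtration by the powers $\I^n$. But already over fields there is a basic question about the next step: is membership in $\I^4$ still governed by a variety of finite type?

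The Milnor conjecture \cite{V03,OVV} does not answer this. It says that a form in $\I^3$ lies in $\I^4$ when a certain sum of symbols vanishes, but it gives no bound on the number of relations needed to see the vanishing. The question has been asked in two guises.
\begin{itemize}
\item The \textbf{Pfister number} of a form $q\in\I^n(K)$ is the least $N$ such that $q$ is a sum of $N$ terms $\pm\langle\!\langle a_1,\dots,a_n\rangle\!\rangle$ in the Witt ring. For $n\le3$ it is bounded in terms of $\dim q$. Brosnan, Reichstein and Vistoli \cite{BRV} showed that for $n=3$ the bound grows at least exponentially, and left open whether there is any bound for $n\ge4$.
\item A \textbf{$p$-generic splitting variety} of a class $\alpha\in H^n(K,\ZZ/p)$ is a smooth $K$-variety $T$ such that $\alpha$ vanishes over $K(T)$, and such that every field over which $\alpha$ vanishes has a finite extension of degree prime to $p$ over which $T$ has a point. For $n=2$, Severi--Brauer varieties serve this purpose \cite{Am}. In higher degrees, such varieties are known for \emph{symbols}: Pfister quadrics, the varieties of Merkurjev and Suslin \cite{MS}, and Rost's norm varieties \cite{Ro,SJ}.
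\end{itemize}
For arbitrary classes, Krashen \cite{Kr} constructs generic splitting objects that are not of finite type. Bounds on symbol lengths are available for fields of finite $u$-invariant and for $C_m$-fields \cite{Sa,Ma}, but they depend on the field. To my knowledge, both problems have remained open in the first case beyond the classical range, even if extensions of degree prime to $p$ are allowed. We solve them in this case, allowing such extensions.

\begin{mainthm}\label{thm:pfister}
For every $d$ there is an integer $N(d)$ with the following property. If $K$ is any field of characteristic not two and $q\in\I^4(K)$ is a form of dimension $d$, then $q$ has Pfister number at most $N(d)$ over some finite extension of $K$ of odd degree.
\end{mainthm}

In particular, the forms of a given dimension in $\I^4$ have finite essential $2$-dimension (Corollary~\ref{cor:versal}).

The cohomological statement holds for all primes $p$. Call a field \textbf{$p$-special} if the degree of each of its finite extensions is a power of $p$. Recall that a class in $H^2(Q,\ZZ/p)$ defines a central extension of the group $Q$, and that its pullback to a Galois group is the obstruction to an embedding problem. It turns out that a class of degree three is also the obstruction to a single finite embedding problem.

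\begin{mainthm}\label{thm:group}
Let $Q$ be a finite group and $\alpha\in H^3(Q,\ZZ/p)$. There is a surjection of finite groups $\pi\colon\Gamma\to Q$ with $\pi^*\alpha=0$ such that, for every $p$-special field $K$ of characteristic not $p$ and every continuous homomorphism $\rho\colon\Gal_K\to Q$,
\[
\rho^*\alpha=0 \quad\Longleftrightarrow\quad \rho\text{ lifts to }\Gamma .
\]
\end{mainthm}

\begin{cor*}
If $K$ contains a primitive $p$-th root of unity, then every class in $H^3(K,\ZZ/p)$ has a geometrically integral $p$-generic splitting variety.
\end{cor*}

Both theorems are deduced from an effective statement about norms. The \textbf{length} of a class in $H^2(K,\ZZ/p)$ is the least number of symbols of which it is a sum.

\begin{mainthm}\label{thm:norm}
Let $K$ be a $p$-special field of characteristic not $p$, and let $E=K(\sqrt[p]{a})$ be an extension of degree $p$. Let $\theta\in H^2(K,\ZZ/p)$ be a class of length at most $r$ with $(a)\cup\theta=0$. Then $\theta$ is the norm of a class in $H^2(E,\ZZ/p)$ of length at most $r+p(n-1)$, for any $n\geq 1$ such that
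\begin{equation}\label{eq:n}
2p(r+pn)\le p^n .
\end{equation}
\end{mainthm}

That $\theta$ is a norm is well known. The new assertion is the bound, which is $r+O(\log r)$ for fixed $p$.

Here is an outline of the proof. We first look for a short preimage of $\theta$ not over $K$ but over the function field of a smooth projective variety $X$ whose cobordism class is a power $v_n^m$ of the $n$-th chromatic generator. Such an $X$ exists, and a dimension count bounds $m$ independently of the long preimage we started from. We then replace $X$ by a subvariety of its $p$-th cyclic power. If $n$ is large compared to the number of parameters involved, this lowers $m$ by one. The price is an error term split by a cyclic extension of degree $p$. This error term is a single symbol, so it can be absorbed using the known theory of symbols. After $m$ steps, $X$ has become an extension of degree prime to $p$.

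The use of cyclic powers to divide by $v_n$, or to pass from $v_n$ to $v_{n+1}$, is not new. It underlies Rost's degree formula and his construction of norm varieties \cite{Ro,SJ}, as well as Vishik's symmetric operations \cite{Vi07,Vi16}. Proposition~\ref{prop:descent} below is a relative version of their computations. Measuring varieties by the powers of $v_n$ that they carry is the point of view of Vishik's work on Morava K-theories \cite{Vi24}.

Since the method produces zero-cycles rather than rational points, we do not know whether the extension of odd degree in Theorem~\ref{thm:pfister} can be dispensed with. Nor do we treat cohomology classes of degree four or more; see Remark~\ref{rem:higher}.

\section{Generalities}
Fix a prime $p$. All fields are assumed to contain a primitive $p$-th root of unity $\zeta$; this is automatic for $p$-special fields of characteristic not $p$. Every field has a $p$-special algebraic extension that is a union of finite extensions of degree prime to $p$ \cite[\S101]{EKM}. Varieties are integral, but not necessarily geometrically integral.

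\subsection{Galois cohomology}
We write $H^j(F):=H^j(F,\ZZ/p)$. Using $\zeta$, we identify $H^1(F)$ with $F^\times/F^{\times p}$ and $H^2(F)$ with the $p$-torsion of the Brauer group. Symbols are denoted $(a_1,\dots,a_j)$, and norms (corestrictions) by $N$. We need the following facts.
\begin{itemize}
\item[(H1)] Every class in $H^2(F)$ is a sum of symbols \cite{MS}. A class split by $F(\sqrt[p]{y})$ is of the form $(y,z)$ \cite[\S4.7]{GS}.
\item[(H2)] If $E=F(\sqrt[p]{a})$ has degree $p$, the sequence
\[
H^2(E)\xrightarrow{\;N\;}H^2(F)\xrightarrow{(a)\cup}H^3(F)\longrightarrow H^3(E)
\]
is exact. (See \cite[Prop.~5.2]{V03} for $p$-special $F$. The general case follows by restriction and corestriction.)
\item[(H3)] The symbol $(a,y)$ vanishes if and only if $a$ is a norm from $F(\sqrt[p]{y})$. The symbol $(a,y,z)$ vanishes if and only if $a$ is a reduced norm of the cyclic algebra of degree $p$ with class $(y,z)$ \cite[Thm~12.2]{MS}.
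\item[(H4)] Along an extension of degree $p$, the norm of a symbol in $H^2$ has length at most $p$ \cite{RT}.
\item[(H5)] A uniformizer of a discrete valuation on $F$, with residue field $\kappa$ of characteristic not $p$, defines a specialization homomorphism $H^*(F)\to H^*(\kappa)$. It sends symbols to symbols, and symbols of units to the symbols of their residues. It commutes with the norm along an unramified inert extension, if the same uniformizer is used there \cite[Ch.~7]{GS}.
\end{itemize}

\subsection{Algebraic cobordism}
Let $L$ be a field of characteristic zero, and let $\Omega_*$ be algebraic cobordism over $L$. We refer to \cite{LM} for everything in this subsection.

For a smooth projective variety $X$, the group $\Omega_*(X)$ is generated by the classes $[Y\to X]$ of morphisms from smooth projective varieties. The coefficient ring $\Omega_*(\Spec L)$ is the Lazard ring $\LL$. The class $[X]\in\LL$ is determined by the Chern numbers of $X$, so it does not change under extensions or automorphisms of the base field. We have two $\LL$-linear maps
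\[
\textstyle\int_X,\ \deg\colon\ \Omega_*(X)\longrightarrow\LL ,
\]
the push-forward to $\Spec L$ and the restriction to $\Spec L(X)$. The generalized degree formula \cite[Thm~4.4.7]{LM} says that every $z\in\Omega_*(X)$ can be written as
\begin{equation}\label{eq:degree}
z=\deg(z)\,[X\xrightarrow{=}X]+\sum_i\omega_i\,[Y_i\to X],\qquad \omega_i\in\LL,\quad \dim Y_i<\dim X .
\end{equation}

The reduction modulo $p$ of the universal $p$-typical formal group law is classified by a graded homomorphism $\LL\to\FF_p[v_1,v_2,\dots]$, where $v_n$ has dimension $p^n-1$. We use Araki's generators, so that the $p$-series $[p](x)$ is the formal sum of the terms $v_nx^{p^n}$ \cite[App.~A2.2]{Ra}. We will compute in the quotients $\FF_p[v_n]$ and $\FF_p[v_n,v_{n+1}]$ in which all other generators are set to zero. Thus
\begin{equation}\label{eq:pseries}
\begin{aligned}
[p](x)&=v_nx^{p^n} &&\text{over }\FF_p[v_n],\\
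[p](x)&\equiv v_nx^{p^n}+v_{n+1}x^{p^{n+1}} \mod (v_n,v_{n+1})^2 &&\text{over }\FF_p[v_n,v_{n+1}].
\end{aligned}
\end{equation}
The image of $[X]$ in $\FF_p[v_n]$ is denoted $[X]_n$. For example, $[\PP^{p-1}]_1=v_1$. For $p=2$, a smooth quadric $X\subset\PP^4$ has $[X]_2=\int_{\PP^4}[2](h)=v_2$, where $h$ is the hyperplane class.

\subsection{Stable properties and their exponents}
\begin{defn}
A property $P$ of field extensions of $L$ is \textbf{stable} if it passes from a field $F$ to all extensions of $F$, and to the residue fields of all discrete valuations of $F$ that are trivial on $L$.

For $n\ge1$, the \textbf{$n$-th exponent} $m_n(P)$ of a stable property is the least $m$ for which there is a smooth projective variety $X$ of dimension $m(p^n-1)$ such that $[X]_n\neq0$ and $P$ holds for $L(X)$. We call such an $X$ \textbf{$n$-minimal} for $P$. If there is no such $m$, then $m_n(P):=\infty$. We write $m_n(P/F)$ for the exponent computed over an extension $F$ of $L$ as base field.
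\end{defn}

Note that $m_n(P)=0$ if and only if $P$ holds for a finite extension of $L$ of degree prime to $p$. This condition does not depend on $n$.

\begin{lem}\label{lem:exp}
Let $P$ and $P'$ be stable, and let $X$ be a smooth projective variety such that $P$ holds for $L(X)$.
\begin{itemize}
\item[(a)] $P$ holds for every field $F$ with $X(F)\neq\emptyset$.
\item[(b)] If some $z\in\Omega_{m(p^n-1)}(X)$ has $\int_Xz\neq0$ in $\FF_p[v_n]$, then $m_n(P)\le m$, and also $m_n(P)\le\dim X/(p^n-1)$.
\item[(c)] If $X$ is $n$-minimal for $P$, then $\int_Xz=\deg(z)[X]$ in $\FF_p[v_n]$ for all $z\in\Omega_*(X)$. If moreover $\dim X<p^{n+1}-1$, this also holds in $\FF_p[v_n,v_{n+1}]$.
\item[(d)] If $X$ is $n$-minimal for $P$, then $m_n(P')\le m_n(P)+m_n(P'/L(X))$.
\item[(e)] The property ``$X(F)\neq\emptyset$'' is stable. If its $n$-th exponent is finite, then $m_n(P)\le\dim X/(p^n-1)$.
\item[(f)] The property $P^+$ that $P$ holds for some finite extension of degree prime to $p$ is stable, and $m_n(P^+)=m_n(P)$.
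\end{itemize}
\end{lem}

\begin{proof}
(a) The local rings of $X$ are regular, so each residue field of $X$ is reached from $L(X)$ by a chain of discrete valuations.

(b) By (a), $P$ holds for the function field of every variety that maps to $X$. The first bound follows by writing $z$ in terms of generators, the second from \eqref{eq:degree}.

(c) By (a) and minimality, $[Y_i]_n=0$ for each $Y_i$ in \eqref{eq:degree}. The two coefficient rings agree in dimensions below $p^{n+1}-1$.

(d) Let $Z$ be $n$-minimal for $P'$ over $L(X)$. By resolution of singularities, $Z$ is the generic fibre of a morphism $\bar Z\to X$ of smooth projective $L$-varieties. By (c), $[\bar Z]_n=[Z]_n[X]_n\neq0$.

(e) Stability follows from properness. Let $X'$ be $n$-minimal for this property. There is a smooth projective $X''$ with a birational morphism $X''\to X'$ and a morphism $X''\to X$. By (c), $[X'']_n=[X']_n\neq0$. Now apply (b) to $[X''\to X]$.

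(f) If $F'/F$ is finite of degree prime to $p$, then any base change of it has a factor of degree prime to $p$, and any discrete valuation of $F$ has an extension to $F'$ of residue degree prime to $p$. So $P^+$ is stable. Clearly $m_n(P^+)\le m_n(P)$. For the converse, apply (d) to a variety that is $n$-minimal for $P^+$.
\end{proof}

\section{Cyclic powers}
We continue to work over a field $L$ of characteristic zero.

\subsection{A relative cyclic power}
For $p=2$, the variety $W$ of the following lemma is a compactification of the relative Hilbert scheme of two points of a fibration of $X$, and $E_0$ is the divisor of non-reduced subschemes.

\begin{lem}\label{lem:W}
Let $X$ be a smooth projective variety of dimension $D$. Let $L\subset F_0\subset L(X)$ be a subfield of transcendence degree $k<D$ that is algebraically closed in $L(X)$, and put $e:=(p-1)(D-k)$. Then there exist a smooth projective variety $W$ of dimension $D+e$, a line bundle $\sL$ on $W$, and smooth prime divisors $E_0,\dots,E_s\subset W$ with morphisms $E_i\to X$, such that:
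\begin{itemize}
\item[(1)] $L(W)$ is an extension of $F_0$, and $L(X)$ embeds over $F_0$ into a cyclic extension of $L(W)$ of degree $p$.
\item[(2)] $\sL^{\otimes p}\cong\sO(E_0+\sum_{i\ge1}a_iE_i)$ for some integers $a_i$.
\item[(3)] The generic fibre of $E_0\to X$ is $\PP^{e-1}_{L(X)}$, and $\sL$ restricts to $\sO(-1)$ on it. For $i\ge1$, the morphism $E_i\to X$ is not dominant.
\end{itemize}
\end{lem}

\begin{proof}
Choose a smooth variety $B$ with function field $F_0$ and a dense open $U\subset X$ on which $X\dashrightarrow B$ is a smooth morphism. Its generic fibre is geometrically integral, so the $p$-fold fibre product $U\times_B\dots\times_BU\subset X^p$ is a smooth variety of dimension $D+e$. The group $G=\ZZ/p$ acts on it by cyclic permutations, freely away from the diagonal, and the conormal bundle of the diagonal does not contain the trivial character. Hence, on some $G$-stable open neighbourhood $V_1$ of the generic point $\eta$ of the diagonal, the ideal of the diagonal is generated by $e$ functions $z_1,\dots,z_e$ on which the generator of $G$ acts by scalars $\zeta^{w_1},\dots,\zeta^{w_e}$, with $0<w_l<p$.

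To make all weights equal, consider the finite flat cover of $V_1$ defined by the equations $t_l^{w_l}=z_l$, and let the generator act on each $t_l$ by $\zeta$. The subscheme $\Delta=\{t_1=\dots=t_e=0\}$ maps isomorphically onto the diagonal of $V_1$, and is its full set-theoretic preimage. As $\Delta$ is smooth of codimension $e$, the cover is smooth along $\Delta$. After shrinking $V_1$ around $\eta$, we may assume that the cover is a smooth variety $V_2$, still finite over $V_1$.

Let $V_3$ be the blow-up of $V_2$ along $\Delta$. The group $G$ fixes the exceptional divisor $\Delta\times\PP^{e-1}$ pointwise and acts freely elsewhere. So $W^\circ:=V_3/G$ is smooth, and the exceptional divisor maps isomorphically onto a divisor $E^\circ\subset W^\circ$. The function $f:=t_1^p$ is invariant, and $L(V_3)=L(W^\circ)(\sqrt[p]{f})$. On $W^\circ$ we have
\[
\divisor(f)=E^\circ+pH^\circ,
\]
where $H^\circ$ is the image of the strict transform of $\{t_1=0\}$. The line bundle $\sO(H^\circ)$ restricts to $\sO(1)$ on the generic fibre of $E^\circ\to\Delta$.

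Choose a smooth projective compactification $W$ of $W^\circ$ such that the map $W^\circ\to X^p/G$ extends to $W$, and such that the closure $E_0$ of $E^\circ$ and all boundary divisors are smooth. Then (1) holds, with the cyclic extension $L(V_3)$ and the embedding given by the first projection $X^p\to X$. Let $E_1,\dots,E_s$ be the boundary divisors along which the order $a_i$ of $f$ is prime to $p$. Then
\[
\divisor(f)=E_0+\sum_{i\ge1}a_iE_i+pH
\]
for a divisor $H$ extending $H^\circ$, and $\sL:=\sO(-H)$ satisfies (2).

The valuation of each $E_i$ is totally ramified in $L(V_3)$. So it has a unique extension, $G$ acts trivially on the residue field of this extension, and its centre on $X^p$ lies in the diagonal. Thus $E_i$ maps to the image of the diagonal in $X^p/G$, which is isomorphic to $X$. The claim about $E_0$ in (3) holds by construction. Finally, if $E_i$ dominates $X$, the centre on $X^p$ is $\eta$. As $V_3\to V_1$ is proper, the valuation of $E_i$ then has a centre on $W^\circ$, so $i=0$.
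\end{proof}

\subsection{Lowering the exponent}
\begin{defn}\label{def:descent}
Let $P$ and $P'$ be stable properties. We say that \textbf{$P$ descends to $P'$ with $k$ parameters} if every finitely generated extension $F/L$ with property $P$ has a subfield $F_0\supset L$, of transcendence degree at most $k$ over $L$, such that the following holds:
\begin{quote}
If $F_1$ is an extension of $F_0$, and $F$ embeds over $F_0$ into a cyclic extension of $F_1$ of degree $p$, then $P'$ holds for $F_1$.
\end{quote}
\end{defn}

\begin{prop}\label{prop:descent}
Suppose that $P$ descends to $P'$ with $k$ parameters.
\begin{itemize}
\item[(1)] If $0<m_n(P)<\infty$ and $k\le p^n-2$, then $m_n(P')\le m_n(P)-1$.
\item[(2)] If $m_n(P)=2$ and $k\le p^n-3$, then $m_{n+1}(P')\le1$.
\end{itemize}
\end{prop}

\begin{proof}
Let $X$ be $n$-minimal for $P$, of dimension $D=m_n(P)(p^n-1)$, and choose $F_0\subset L(X)$ as in the definition. We may replace $F_0$ by its algebraic closure in $L(X)$, and $k$ by its transcendence degree. Then $k<D$, so Lemma~\ref{lem:W} applies, and $P'$ holds for $L(W)$.

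Put $\lambda:=c_1(\sL)$ and $\epsilon_i:=c_1(\sO(E_i))$. By part (2) of that lemma and the formal group law,
\[
[p](\lambda)=\epsilon_0+\sum_{i\ge1}\epsilon_iu_i
\]
for some power series $u_i$ in $\epsilon_0,\dots,\epsilon_s$. Hence, for all $l\ge0$,
\[
\int_W\lambda^l\,[p](\lambda)=\int_{E_0}\lambda^l+\sum_{i\ge1}\int_{E_i}\lambda^lu_i .
\]
Pushing the classes on the right forward to $X$, and using part (3), we obtain $z_l\in\Omega_*(X)$ with
\begin{equation}\label{eq:key}
\int_W\lambda^l\,[p](\lambda)=\int_Xz_l,\qquad \deg(z_l)=\int_{\PP^{e-1}}c_1(\sO(-1))^l .
\end{equation}

(1) Take $l=e-1$, so that $\deg(z_l)=\pm1$. By \eqref{eq:pseries} and Lemma~\ref{lem:exp}(c), the image of \eqref{eq:key} in $\FF_p[v_n]$ reads
\begin{equation}\label{eq:divide}
v_n\int_W\lambda^{e-1+p^n}=\pm[X]_n\neq0 .
\end{equation}
The class $\lambda^{e-1+p^n}$ on $W$ has dimension $D-(p^n-1)$. Now apply Lemma~\ref{lem:exp}(b) to $W$.

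(2) We compute in $\FF_p[v_n,v_{n+1}]$ and write $\mathfrak m=(v_n,v_{n+1})$. We may assume that all integrals over $W$ lie in $\mathfrak m$, for otherwise $m_{n+1}(P')=0$. This time, take
\[
l:=e-1+p^n-p^{n+1}.
\]
As $e=(p-1)(2p^n-2-k)\ge(p-1)(p^n+1)$, we have $l\ge p-2\ge0$. Since $D=2(p^n-1)<p^{n+1}-1$, the class $[X]$ is a multiple of $v_n^2$, and by Lemma~\ref{lem:exp}(c) so is $\int_Xz_l$. Thus \eqref{eq:pseries} and \eqref{eq:key} give
\[
v_n\int_W\lambda^{l+p^n}+v_{n+1}\int_W\lambda^{e-1+p^n}\equiv0\mod(v_n^2)+\mathfrak m^3 .
\]
The second integral has dimension $p^n-1$, so by \eqref{eq:divide} it is a non-zero scalar multiple of $v_n$. Comparing coefficients of $v_nv_{n+1}$, we see that $v_{n+1}$ occurs in the first integral with a non-zero coefficient. The class $\lambda^{l+p^n}$ has dimension $p^{n+1}-1$, and we conclude again by Lemma~\ref{lem:exp}(b).
\end{proof}

\section{Symbol length}
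For $\theta\in H^2(L)$, let $S_c(\theta)$ be the property of an extension $F/L$ that $\theta_F$ has length at most $c$. It is stable by (H5).

\begin{prop}\label{prop:length}
Let $L$ have characteristic zero, and let $\theta\in H^2(L)$ have length at most $\ell$, where $\ell\ge n-1$. Then
\[
m_n(S_{n-1}(\theta))\le\ell-(n-1).
\]
\end{prop}

\begin{proof}
For a given $n$, it suffices to treat the case $\ell=n$ over all base fields. Indeed, applying this case to $n$ of the symbols gives $m_n(S_{\ell-1}(\theta))\le1$ for $\ell\geq n$, and we can iterate using Lemma~\ref{lem:exp}(d). We now argue by induction on $n$.

For $n=1$, the class $\theta$ is a symbol. It is split by the function field of a Severi--Brauer variety $X$ of dimension $p-1$, and $[X]_1=[\PP^{p-1}]_1\neq0$.

For $p=2$ we also treat $n=2$ directly. Here $\theta$ is the class of a biquaternion algebra. Let $X\subset\PP^4$ be the quadric defined by a non-degenerate five-dimensional subform of its Albert form. Then $[X]_2\neq0$. Over $L(X)$ the Albert form is isotropic, so $\theta$ has length at most one \cite[Thm~16.5]{KMRT}.

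For the step from $n$ to $n+1$, let $\theta$ have length at most $n+1$. By the induction hypothesis, $m_n(S_{n-1}(\theta))\le2$. We claim that $S_{n-1}(\theta)$ descends to $S_n(\theta)$ with $p^n-3$ parameters. Granting this, we are done: if the exponent is $2$, apply Proposition~\ref{prop:descent}(2); if it is $1$ or $0$, then $S_n(\theta)$ has exponent zero, by Proposition~\ref{prop:descent}(1) or trivially.

To prove the claim, write $\theta_F=\sum_{i=1}^{n-1}(u_i,u_i')$ and let $F_0$ be generated over $L$ by the $u_i$ and $u_i'$. For $F_1$ as in Definition~\ref{def:descent}, the class $\theta-\sum_i(u_i,u_i')\in H^2(F_1)$ is split by a cyclic extension of degree $p$, so it is a symbol by (H1). This uses $2(n-1)$ parameters. We have $2(n-1)\le p^n-3$ for all $n\geq 1$ if $p$ is odd, and for all $n\ge3$ if $p=2$.

In the remaining case $p=n=2$ we may only use one parameter, and we take $F_0=L(u_1)$. If $F_1'/F_1$ is the quadratic extension containing $F$, then $\theta_{F_1}$ is split by $F_1'(\sqrt{u_1})$. So its index divides four, and by Albert's theorem \cite[Thm~16.1]{KMRT} it has length at most two.
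\end{proof}

\section{Norms of bounded length}
We now prove Theorem~\ref{thm:norm}. Let $L$ be a field of characteristic zero, not necessarily $p$-special, and let $E=L(\sqrt[p]{a})$ have degree $p$. Let $\theta\in H^2(L)$ have length at most $r$, suppose that $(a)\cup\theta=0$, and let $n$ satisfy \eqref{eq:n}.

For $c\ge0$, consider the following property of an extension $F/L$.
\begin{quote}
$P_c$:\quad Either $a$ is a $p$-th power in $F$, or $\theta_F=N(\beta)$ for a class $\beta\in H^2(F(\sqrt[p]{a}))$ of length at most $c$.
\end{quote}
It is stable by (H5). In the second case, write $\beta$ as a sum of $c$ symbols, expand their $2c$ entries in the powers of $\sqrt[p]{a}$, and let $F_0\subset F$ be generated over $L$ by the coefficients. We call $F_0$ a \textbf{field of parameters}. It has transcendence degree at most $2pc$, and the same sum of symbols defines a class $\beta_0$ over $F_0(\sqrt[p]{a})$. The \textbf{error term}
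\[
\delta:=\theta_{F_0}-N(\beta_0)\in H^2(F_0)
\]
vanishes over $F$, and has length at most $r+pc$ by (H4). Moreover,
\begin{equation}\label{eq:error}
(a)\cup\delta=0\quad\text{in }H^3(F_0),
\end{equation}
by the hypothesis on $\theta$ and the projection formula.

\begin{lem}\label{lem:finite}
The exponent $m_n(P_{n-1})$ is finite.
\end{lem}

\begin{proof}
By (H2), $\theta=N(\beta)$ for some $\beta\in H^2(E)$, of finite but unknown length. Proposition~\ref{prop:length} provides a smooth projective $E$-variety $Z$ with $[Z]_n\neq0$ such that $\beta$ has length at most $n-1$ over $E(Z)$. The Weil restriction $R_{E/L}Z$ is smooth and projective. Over $E$ it becomes the product of the $p$ conjugates of $Z$, so its class is $[Z]_n^p\neq0$. Let $X$ be a component with $[X]_n\neq0$. If $a$ is not a $p$-th power in $L(X)$, then $Z$ has a point over the field $E\otimes_LL(X)$, and $\beta$ has length at most $n-1$ over this field by Lemma~\ref{lem:exp}(a). So $P_{n-1}$ holds for $L(X)$.
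\end{proof}

The next lemma removes the dependence on the length of this $\beta$.

\begin{lem}\label{lem:bound}
We have $m_n(P_{n-1})\le m$, where $m:=r+(p-1)(n-1)$.
\end{lem}

\begin{proof}
Let $X$ be $n$-minimal for $P_{n-1}$. The element $a$ is not a $p$-th power in $L(X)$, for otherwise $X$ would be an $E$-variety and $[X]$ would be divisible by $p$. Let $F_0\subset L(X)$ be a field of parameters, with error term $\delta$ of length at most $r+p(n-1)$.

By Proposition~\ref{prop:length}, there is a smooth projective $F_0$-variety $Z$ of dimension at most $m(p^n-1)$, with $[Z]_n\neq0$, such that $\delta$ has length at most $n-1$ over $F_0(Z)$. Over this field, $\delta$ is the class of an algebra of degree $p^{n-1}$. Let $\Sigma$ be its Severi--Brauer variety, and let $Y$ be a smooth projective $L$-variety with the same function field as $\Sigma$. As $\delta$ vanishes over $L(Y)$, the property $P_{n-1}$ holds for $L(Y)$. From \eqref{eq:n} we have $2pn\le p^{n-1}$, so
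\[
\dim Y\le 2p(n-1)+m(p^n-1)+(p^{n-1}-1)<(m+1)(p^n-1).
\]
By Lemma~\ref{lem:exp}(e), it remains to show that the property ``$Y$ has a point'' has finite $n$-th exponent.

The base change of $Z$ from $F_0$ to $L(X)$ has a component $Z'$ with $[Z']_n\neq0$. The function field of $Z'$ contains both $F_0(Z)$ and $L(X)$. So $\delta$ vanishes over it, and $\Sigma$ has a point over it. By Lemma~\ref{lem:exp}(a), applied to $\Sigma$ over the base field $F_0(Z)$, so does $Y$. Thus the exponent in question is finite over $L(X)$, and by Lemma~\ref{lem:exp}(d) it is finite over $L$.
\end{proof}

\begin{lem}\label{lem:absorb}
The property $P_c$ descends to $P_{c+1}^+$ with $2pc$ parameters.
\end{lem}

\begin{proof}
Suppose that $P_c$ holds for $F$. If $a$ is a $p$-th power in $F$, take $F_0=L(\sqrt[p]{a})$. Otherwise, let $F_0$ be a field of parameters, with error term $\delta$, and let $F_1$ be as in Definition~\ref{def:descent}. We may assume that $a$ is not a $p$-th power in $F_1$ and that $\delta_{F_1}\neq0$.

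Since $\delta$ vanishes over $F$, the class $\delta_{F_1}$ is split by a cyclic extension of degree $p$. So it is a symbol, the class of a division algebra $A$ of degree $p$. By \eqref{eq:error} and (H3), $a$ is the reduced norm of an element of $A$. Hence $a$ is a norm from a maximal subfield $M\subset A$. Let $F_2$ be the fixed field of a Sylow $p$-subgroup in the Galois closure of $M/F_1$. Then $F_2/F_1$ has degree prime to $p$, and $MF_2=F_2(\sqrt[p]{b})$ for some $b\in F_2^\times$.

Over $F_2$ we now have $\delta=(b,u)$ for some $u\in F_2^\times$, and $(a,b)=0$. By (H3), $b=N(x)$ for some $x\in F_2(\sqrt[p]{a})^\times$. The projection formula gives
\[
\theta_{F_2}=N(\beta_0)+(b,u)=N\big(\beta_0+(x,u)\big),
\]
so $P_{c+1}$ holds for $F_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
Put $C:=r+p(n-1)$. For all $c\le C$, we have $2pc\le p^n-2$ by \eqref{eq:n}. So by Lemma~\ref{lem:absorb}, Proposition~\ref{prop:descent}(1) and Lemma~\ref{lem:exp}(f),
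\[
m_n(P_{c+1})\le\max\{m_n(P_c)-1,\,0\}\qquad\text{for }n-1\le c<C .
\]
Lemma~\ref{lem:bound} says that $m_n(P_{n-1})\le C-(n-1)$. It follows that $m_n(P_C)=0$. That is, $P_C$ holds for a finite extension $L'/L$ of degree prime to $p$. If $K$ has characteristic zero, take $L=K$. Then $L'=K$, and the theorem is proved.

If $K$ has positive characteristic, then $K$ is perfect, being $p$-special of characteristic not $p$. Let $L$ be the fraction field of the ring of Witt vectors over $K$. It contains a lift of $\zeta$. Lift $a$ and the entries of a presentation of $\theta$ to units. The resulting classes are the inflations of $(a)$ and $\theta$ along $\Gal_L\to\Gal_K$, so their product vanishes. We obtain $L'/L$ as above. Its residue field has degree prime to $p$ over $K$, hence equals $K$, and $L'(\sqrt[p]{a})/L'$ is unramified with residue extension $E/K$. Now specialize using (H5).
\end{proof}

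\begin{rem}\label{rem:higher}
The argument terminates because the error term in Lemma~\ref{lem:absorb} is a single symbol, so that the number of parameters grows only linearly. For classes $\theta$ of degree three or more, a class split by a cyclic extension need not be a symbol. This is the main obstacle to extending the proof to higher degrees.
\end{rem}

\section{Splitting varieties and Pfister numbers}
\subsection{Ultraproducts}
Let $(K_i)_i$ be a family of $p$-special fields of characteristics different from $p$, let $\mathcal U$ be an ultrafilter on the index set, and let $K^*$ be the ultraproduct. By \L o\'s's theorem, a finite system of polynomial equations and inequations over $K^*$ has a solution if and only if the corresponding system over $K_i$ has one for almost all $i$. Every finite extension of $K^*$ is an ultraproduct of extensions of the $K_i$ of the same degree. In particular, $K^*$ is $p$-special.

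The field $K^*$ is the filtered colimit of the rings $\prod_{i\in J}K_i$ for $J\in\mathcal U$, and \'etale cohomology commutes with such colimits. We thus have homomorphisms
\[
\iota\colon H^j(K^*)\longrightarrow\prod\nolimits_{\mathcal U}H^j(K_i)
\]
to the ultraproducts of the cohomology groups. They are compatible with symbols and cup products, with restrictions and norms along finite separable extensions, and with the characteristic classes of torsors under finite groups.

\begin{prop}\label{prop:ultra}
The map $\iota$ is injective for $j\le3$.
\end{prop}

\begin{proof}
For $j\le2$ this follows from \L o\'s's theorem. Indeed, the conditions that an element be a $p$-th power, or that a given central simple algebra be a matrix algebra, ask for solutions of finite polynomial systems.

Let $\alpha\in H^3(K^*)$ with $\iota(\alpha)=0$. The class $\alpha$ vanishes over a Galois extension of some degree $p^s$. We show that $\alpha=0$ by induction on $s$, for all families $(K_i)_i$ at once. If $s>0$, this extension has a cyclic subextension $E^*=K^*(\sqrt[p]{a})$ of degree $p$. It is the ultraproduct of the $p$-special fields $E_i=K_i(\sqrt[p]{a_i})$, so $\alpha_{E^*}=0$ by induction. By (H2),
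\[
\alpha=(a)\cup\theta\quad\text{for some }\theta\in H^2(K^*).
\]
Let $r$ be the length of $\theta$ and write $\iota(\theta)=(\theta_i)_i$. For almost all $i$, the class $\theta_i$ has length at most $r$ and satisfies $(a_i)\cup\theta_i=0$. By Theorem~\ref{thm:norm}, $\theta_i=N(\beta_i)$ for classes $\beta_i\in H^2(E_i)$ of length bounded independently of $i$. Their entries define a class $\beta\in H^2(E^*)$ with $\iota(\beta)=(\beta_i)_i$. By the case $j=2$ we have $\theta=N(\beta)$, and therefore $\alpha=(a)\cup N(\beta)=0$.
\end{proof}

\subsection{Generic splitting}
\begin{proof}[Proof of Theorem~\ref{thm:group}]
Let $\mathcal C$ be the set of isomorphism classes of homomorphisms $\Gamma\to Q$ from finite groups under which $\alpha$ pulls back to zero. Write $\Gamma\le\Gamma'$ if there is a homomorphism $\Gamma\to\Gamma'$ over $Q$, and let $\mathcal C'\subset\mathcal C$ consist of the surjections. Any $\Gamma_1,\Gamma_2\in\mathcal C$ have an upper bound in $\mathcal C'$. To see this, let $\Pi$ be the free profinite product of $\Gamma_1$, $\Gamma_2$ and a free profinite group of finite rank that surjects onto $Q$. Then $H^3(\Pi,\ZZ/p)=H^3(\Gamma_1,\ZZ/p)\oplus H^3(\Gamma_2,\ZZ/p)$ by \cite[Thm~4.1.4]{NSW}. So $\alpha$ vanishes on $\Pi$, hence on a finite quotient of $\Pi$ through which $\Pi\to Q$ factors.

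The implication ``$\Leftarrow$'' holds for every $\Gamma\in\mathcal C'$. Suppose that ``$\Rightarrow$'' fails for every $\Gamma\in\mathcal C'$, and choose counterexamples $(K_\Gamma,\rho_\Gamma)$. As $\mathcal C'$ is directed, it carries an ultrafilter that contains the set $\{\Gamma\mid\Gamma\ge\Gamma_0\}$ for every $\Gamma_0\in\mathcal C$. Let $K^*$ be the corresponding ultraproduct. The ultraproduct of the Galois $Q$-algebras defined by the $\rho_\Gamma$ is a Galois $Q$-algebra over $K^*$, given by some $\rho\colon\Gal_{K^*}\to Q$. We have $\iota(\rho^*\alpha)=0$, so $\rho^*\alpha=0$ by Proposition~\ref{prop:ultra}.

Hence $\rho$ factors through some $\Gamma_0\in\mathcal C$. That a given Galois $Q$-algebra is induced from a Galois $\Gamma_0$-algebra is expressed by a finite polynomial system in the structure constants. So for almost all $\Gamma$, a conjugate of $\rho_\Gamma$ lifts to $\Gamma_0$. Choose such a $\Gamma$ with $\Gamma\ge\Gamma_0$. Then a conjugate of $\rho_\Gamma$ lifts to $\Gamma$. As $\Gamma\to Q$ is surjective, so does $\rho_\Gamma$ itself, a contradiction.
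\end{proof}

\begin{proof}[Proof of the corollary to Theorem~\ref{thm:group}]
The given class is inflated from some $\alpha\in H^3(Q,\ZZ/p)$, where $Q=\Gal(M/K)$ for a finite Galois extension $M$. Let $\pi\colon\Gamma\to Q$ be as in the theorem. Choose a faithful linear representation $V$ of $\Gamma$ over $K$, let $V^\circ\subset V$ be the dense open subset on which $\Gamma$ acts freely, and put
\[
T:=(V^\circ\times_K\Spec M)/\Gamma .
\]
This is a smooth, geometrically integral variety. Over $T$, the $Q$-torsor $\Spec M$ lifts to a $\Gamma$-torsor, so our class vanishes over $K(T)$.

Conversely, suppose that it vanishes over $F\supset K$. Let $F'$ be a $p$-special union of finite extensions of $F$ of degree prime to $p$. By the theorem, the $Q$-torsor lifts to a $\Gamma$-torsor over $F'$. The twist of $V^\circ_{F'}$ by this torsor maps to $T$. By Hilbert's Theorem~90, the twist is a dense open subset of an affine space, so it has a point over the infinite field $F'$. The resulting point of $T$ is defined over a finite subextension of $F'/F$.
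\end{proof}

\subsection{Pfister numbers}
We finally take $p=2$. Recall that $\I^j(K)$ is additively generated by the $j$-fold Pfister forms, and that $\langle\!\langle a_1,\dots,a_j\rangle\!\rangle\mapsto(a_1,\dots,a_j)$ defines a homomorphism $e_j\colon\I^j(K)\to H^j(K)$ with kernel $\I^{j+1}(K)$ \cite{V03,OVV}.

\begin{proof}[Proof of Theorem~\ref{thm:pfister}]
An identity in the Witt ring of an algebraic extension already holds over a finite subextension. So it suffices to bound the Pfister numbers over $2$-special fields. Suppose that there are $2$-special fields $K_1,K_2,\dots$ of characteristics not two and $d$-dimensional forms $q_i\in\I^4(K_i)$ of Pfister number greater than $i$. Let $q$ be their ultraproduct along a non-principal ultrafilter, a $d$-dimensional form over $K^*$.

Suppose that $q\in\I^j(K^*)$ for some $j\le3$, and write $q$ as a signed sum of $j$-fold Pfister forms. Such an identity is witnessed by an isometry between two forms, so it holds over $K_i$ for almost all $i$. Hence $\iota(e_j(q))=(e_j(q_i))_i=0$. By Proposition~\ref{prop:ultra}, $e_j(q)=0$, that is, $q\in\I^{j+1}(K^*)$.

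It follows that $q\in\I^4(K^*)$. So $q$ is a signed sum of some number $N$ of four-fold Pfister forms. The same is then true of almost all $q_i$, a contradiction.
\end{proof}

\begin{cor}\label{cor:versal}
For every even $d$, there are a scheme $X$ of finite type over $\ZZ[\frac12]$ and a symmetric bundle of rank $d$ over $X$ with the following properties. Its pullback along any field-valued point of $X$ lies in $\I^4$, and every $d$-dimensional form in $\I^4$ becomes isometric to such a pullback over an extension of odd degree. In particular, these forms have bounded essential $2$-dimension.
\end{cor}

\begin{proof}
Put $N=N(d)$. Let $X$ parametrize the invertible entries of a diagonal form $q$ of rank $d$ and of $2N$ four-fold Pfister forms $\pi_i^{\pm}$, together with an isometry
\[
q\perp\pi_1^-\perp\dots\perp\pi_N^-\;\cong\;\tfrac d2\langle1,-1\rangle\perp\pi_1^+\perp\dots\perp\pi_N^+ .
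\]
The tautological form $q$ has the required properties by Theorem~\ref{thm:pfister}, since a sum can be padded with hyperbolic Pfister forms and Witt equivalent forms of equal dimension are isometric.
\end{proof}

\begin{thebibliography}{KMRT}
\bibitem[Am]{Am} S.~A. Amitsur, \emph{Generic splitting fields of central simple algebras}, Ann. of Math. \textbf{62} (1955), 8--43.
\bibitem[BRV]{BRV} P. Brosnan, Z. Reichstein and A. Vistoli, \emph{Essential dimension, spinor groups, and quadratic forms}, Ann. of Math. \textbf{171} (2010), 533--544.
\bibitem[EKM]{EKM} R. Elman, N. Karpenko and A. Merkurjev, \emph{The algebraic and geometric theory of quadratic forms}, Amer. Math. Soc., 2008.
\bibitem[GS]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge Univ. Press, 2006.
\bibitem[KMRT]{KMRT} M.-A. Knus, A. Merkurjev, M. Rost and J.-P. Tignol, \emph{The book of involutions}, Amer. Math. Soc., 1998.
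\bibitem[Kr]{Kr} D. Krashen, \emph{Period and index, symbol lengths, and generic splittings in Galois cohomology}, Bull. Lond. Math. Soc. \textbf{48} (2016), 985--1000.
\bibitem[LM]{LM} M. Levine and F. Morel, \emph{Algebraic cobordism}, Springer, 2007.
\bibitem[Ma]{Ma} E. Matzri, \emph{Symbol length in the Brauer group of a field}, Trans. Amer. Math. Soc. \textbf{368} (2016), 413--427.
\bibitem[MS]{MS} A.~S. Merkurjev and A.~A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{46} (1982), 1011--1046.
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem[OVV]{OVV} D. Orlov, A. Vishik and V. Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. \textbf{165} (2007), 1--13.
\bibitem[Ra]{Ra} D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.
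\bibitem[RT]{RT} S. Rosset and J. Tate, \emph{A reciprocity law for $K_2$-traces}, Comment. Math. Helv. \textbf{58} (1983), 38--47.
\bibitem[Ro]{Ro} M. Rost, \emph{Norm varieties and algebraic cobordism}, Proc. ICM (Beijing, 2002), Vol.~II, 77--85.
\bibitem[Sa]{Sa} D.~J. Saltman, \emph{Finite $u$ invariant and bounds on cohomology symbol lengths}, preprint, 2011.
\bibitem[SJ]{SJ} A. Suslin and S. Joukhovitski, \emph{Norm varieties}, J. Pure Appl. Algebra \textbf{206} (2006), 245--276.
\bibitem[Vi07]{Vi07} A. Vishik, \emph{Symmetric operations in algebraic cobordism}, Adv. Math. \textbf{213} (2007), 489--552.
\bibitem[Vi16]{Vi16} A. Vishik, \emph{Symmetric operations for all primes and Steenrod operations in algebraic cobordism}, Compos. Math. \textbf{152} (2016), 1052--1070.
\bibitem[Vi24]{Vi24} A. Vishik, \emph{Isotropic and numerical equivalence for Chow groups and Morava K-theories}, Invent. Math. \textbf{237} (2024), 779--808.
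\bibitem[Vo]{V03} V. Voevodsky, \emph{Motivic cohomology with $\ZZ/2$-coefficients}, Publ. Math. IH\'ES \textbf{98} (2003), 59--104.
\bibitem[Zi]{Z} M. Zibrowius, \emph{The $\gamma$-filtration on the Witt ring of a scheme}, arXiv preprint, 2014.
\end{thebibliography}

\end{document}
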